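\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\B}{{\mathbb B}}
\newcommand{\tg}{{\mathrm{tg}}}
\newcommand{\eps}{\varepsilon}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lema}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{prop}[teo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{rmrk}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Thom's conjecture for Lagrangian systems]{Thom's gradient conjecture for Lagrangian systems and asymptotes at equilibria}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every orbit of a mechanical system converging to an equilibrium of a real analytic potential has finite length and a limit direction, and that its rate of decay belongs to a finite list. The critical point may be degenerate and non-isolated, and the dimension is arbitrary. Thom's gradient conjecture, a theorem of Kurdyka, Mostowski and Parusi\'nski, is recovered from the potentials $-|\nabla\varphi|^2/2$. The result extends to magnetic fields and to singular potentials, in both cases up to a sharp threshold.
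\end{abstract}

\maketitle

\section{Introduction}

Orbits converging to an equilibrium have been a basic tool in the theory of instability since Lyapunov. Most of the work on them consists in constructing one such orbit. This paper takes up the complementary problem of describing all of them.

In \cite{Burgos}, Burgos approached this problem with a McGehee blowup. Let $f$ be the restriction to the unit sphere of the first non-zero jet of a real analytic potential. He proved that the direction $x/|x|$ of an orbit converging to the equilibrium accumulates on a connected component of the critical locus of $f$ on which $f\leq0$. This leaves open whether the direction converges or wanders forever along the component. If $f$ vanishes on the component, then the blowup does not detect the speed of the orbit either.

We settle both questions for every real analytic potential. The direction converges, and the orbit decays either exponentially or as a rational power of time.

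Any proof of this must also prove Thom's gradient conjecture, because the gradient lines of a function $\varphi$ are zero energy orbits of the potential $-|\nabla\varphi|^2/2$. The proof of that conjecture in \cite{KMP} rests on two facts: the velocity is an analytic function of the position, and $\varphi$ is monotone. Neither has a counterpart for a general potential, where the particle may bounce between the walls of narrow valleys of many different widths.

The main object in our proof is a perturbation of the radial vector field which follows all these valleys and has an almost non-negative derivative. It corrects the Lyapunov function of the McGehee blowup so that it remains almost monotone at the scale which the orbit selects, whatever that scale is. We construct the field first on finite sets of points, by differentiating along arcs, and then globally, with the finiteness principle of Fefferman and Shvartsman. The same principle gives a \L ojasiewicz inequality for the corrected function.

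\subsection{Statement of the results}

Let $U$ be a real analytic function near a critical point $p$, with $U(p)=0$. Let $g$ be a Riemannian metric and $\mu$ a one-form, both of class $C^2$. The Lagrangian and the energy are
$$L(x,v)=g_x(v,v)/2+\mu_x(v)-U(x),\qquad H(x,v)=g_x(v,v)/2+U(x).$$
We work in a real analytic chart with values in $\R^n$, normalized by an affine map so that $p=0$ and $g_p$ is the Euclidean product.

We say that the magnetic field is \emph{negligible} on a set if there are $C,\eta>0$ such that, on this set,
\begin{equation}\label{negligible}
|x|\,|d\mu(x)|\,\leq\,C\,|x|^{\eta}\,|U(x)|^{1/2}.
\end{equation}
For mechanical systems $\mu=0$, and the condition is void.

\begin{teo}\label{main}
There is a finite set $\mathcal C$ of pairs $(l,a)$, with $l\geq2$ rational and $a>0$, which depends only on $U$ and $g_p$ and has the following property. Let $x(t)$, $t\geq t_0$, be a non-constant orbit converging to $(p,0)$ in phase space, along which the magnetic field is negligible. Then:
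\begin{enumerate}
\item The curves $x$ and $x/|x|$ have finite length. In particular, the asymptote
$$q_*=\lim_{t\to+\infty}x(t)/|x(t)|$$
exists.
\item For some $(l,a)\in\mathcal C$, either $l=2$ and $t^{-1}\log|x(t)|\to-\sqrt{2a}$, or $l>2$ and
$$x(t)=\left((l/2-1)\sqrt{2a}\;t\right)^{-2/(l-2)}\,\big(q_*+o(1)\big).$$
\end{enumerate}
\end{teo}

Thus, to leading order, the orbit moves on a ray under the potential $-a\,r^l$. The exponent $l$ can be greater than the degree of the first non-zero jet.

If $\varphi$ and $g$ are real analytic, then a solution of $\dot x=-\mathrm{grad}_g\,\varphi$ satisfies $\nabla_{\dot x}\dot x=-\mathrm{grad}_g\,U$ with $U=-\Vert\mathrm{grad}_g\,\varphi\Vert_g^2/2$. So the first item contains the main theorem of \cite{KMP}, which is not used in the proof.

Convergence itself is automatic for orbits of critical energy which stay near $p$. The following is the mechanical form of the theorem of \L ojasiewicz \cite{Loj}.

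\begin{prop}[Convergence of critical orbits]\label{confined}
Suppose that the magnetic field is negligible on $\{U\leq0\}$. There are $\theta>0$ and a neighbourhood $B$ of $p$ such that every zero energy orbit contained in $B$ for $t\geq t_0$ satisfies
$$\int_t^{+\infty}|\dot x|\,\leq\,|U(x(t))|^{\theta},\qquad t\geq t_0.$$
The orbit converges to an equilibrium and, unless it is constant, has an asymptote there.
\end{prop}

The \emph{weak magnetism hypothesis} of \cite{Burgos} is the inequality $d-l_0/2\geq1$, where $l_0$ and $d$ are the degrees of the first non-zero jets of $U$ and $\mu$.

\begin{cor}\label{weak}
Suppose that $g$ and $\mu$ are real analytic, that the weak magnetism hypothesis holds, and that zero is a regular value of $f$. Then the conclusions of Theorem \ref{main} hold for every non-constant orbit converging to $(p,0)$.
\end{cor}

The method applies to collisions as well, with no homogeneity assumption.

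\begin{prop}[Asymptotes at a singularity]\label{collision}
Suppose instead that $U$ is globally subanalytic and $C^2$ on a punctured ball, with $U\to-\infty$ and $|x|^2\,U\to0$ at the origin. For every orbit, of any energy, which tends to the origin as $t$ increases to $T$, the curve $x/|x|$ has finite length and
$$x(t)=\left((1-l/2)\sqrt{2a}\,(T-t)\right)^{2/(2-l)}\,\big(q_*+o(1)\big),\qquad |q_*|=1.$$
Here $(l,a)$ belongs to a finite subset of $(\Q\cap(-2,0))\times(0,+\infty)$ depending only on $U$ and $g_p$.
\end{prop}

These statements are sharp. In section \ref{sharpness} we give spiralling orbits which show that $\eta=0$ cannot be allowed in \eqref{negligible}, that the regular value hypothesis cannot be removed from Corollary \ref{weak}, and that $|x|^2\,U$ cannot be merely bounded in Proposition \ref{collision}. Like Thom's conjecture, our results concern secants. We do not prove that $\dot x/|\dot x|$ converges.

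\subsection{Some history on asymptotic orbits}

Kozlov and Palamodov \cite{KP} constructed an asymptotic orbit when the first non-zero jet of the potential takes negative values. Their method starts from a formal series with a prescribed leading term, and it is developed at length in \cite{KF}. Recently, Yuan \cite{Yuan} obtained an asymptotic orbit at every non-minimum critical point of a real analytic potential in Newtonian mechanics. These constructions produce orbits with an asymptote, but they do not exclude orbits without one.

The closest earlier statement about all orbits is the one of \cite{Burgos} recalled above. It gives an asymptote when the critical points of $f$ in $\{f\leq0\}$ are isolated. The Lyapunov function used there goes back to McGehee \cite{McGehee}, and it was applied to singularities with a generic homogeneous leading term by Devaney \cite{Devaney}. The idea of pairing the momentum with a deformed radial field is central to the work of Palamodov on instability \cite{Pal95,Pal20}.

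In celestial mechanics, the existence of the asymptote at a collision is the infinite spin problem. Moeckel and Montgomery \cite{MM} solved it for planar total collisions with an isolated limit shape, and Wang and Yu \cite{WY} solved it in general. There the potential is homogeneous, and the limit directions lie where it is analytic and non-zero. The essential case in the present paper is the opposite one.

For gradient lines, finite length is due to \L ojasiewicz \cite{Loj} and the limit of secants to Kurdyka, Mostowski and Parusi\'nski \cite{KMP}. The latter theorem has been extended to arbitrary o-minimal structures in \cite{DJK}, and to parabolic and elliptic evolution equations with a non-zero first order term by Choi and Hung \cite{CH}. It fails for smooth functions \cite{Gruen}, hence so does Theorem \ref{main}.

We borrow from \cite{KMP} the plan of finding first a characteristic exponent, then a critical value, and then a \L ojasiewicz inequality. The final summation is the usual \L ojasiewicz--Simon argument \cite{Simon}. The use of the preparation theorem to produce Lipschitz vector fields comes from the theory of Lipschitz stratifications \cite{Par}. The refinement of convex sets by Helly's theorem in Lemma \ref{centres} is a standard device in the work of Fefferman and Shvartsman, see \cite{FS}.

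\section{Subanalytic functions and Lipschitz selections: preliminaries}

This section collects the known results that we use. Throughout, $\B$ is the closed unit ball of $\R^n$. We write $u\lesssim v$ for $u\leq Cv$, and $u\asymp v$ when also $v\lesssim u$.

\emph{Subanalytic} means globally subanalytic, that is, definable in the structure $\R_{\rm an}$. \emph{Definable} means definable in the expansion of $\R_{\rm an}$ by all real power functions. Both structures are o-minimal and polynomially bounded, and both have definable choice \cite{vdDM,Miller}. A definable germ $w:(0,\eps)\to\R^k$ is $C^1$ near zero. Either it vanishes identically or it has an \emph{exponent} $\beta\in\R$, with
\begin{equation}\label{puiseux}
w(s)=s^\beta\,(w_0+o(1)),\quad w_0\neq0,\qquad s\,w'(s)=\beta\,w(s)+o(|w(s)|).
\end{equation}
The exponent is rational if $w$ is subanalytic. Note that $s\,w'(s)\to0$ if $w$ is bounded.

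\begin{lema}\label{preparation}
Given finitely many subanalytic functions $w(\pi,c)$ on $\R^k\times\R$, there are a constant $C$ and finitely many subanalytic functions $a_i(\pi)$ such that, whenever $c$ differs from every $a_i(\pi)$, each $w$ is differentiable in $c$ and
$$|\partial_c w|\,\leq\,C\,|w|\,/\min_i|c-a_i(\pi)|.$$
\end{lema}
\begin{proof}
By the preparation theorem \cite{Par,LR}, $\R^k\times\R$ is a finite union of subanalytic graphs and bands between graphs such that, on every band,
$$w=A(\pi)\,|c-a(\pi)|^{e}\;V(\Psi(\pi,c)),\qquad c\neq a(\pi).$$
Here $\Psi$ is a bounded map with components of the form $A_j(\pi)|c-a(\pi)|^{e_j}$, and $V$ is analytic and nowhere zero near the closure of the image of $\Psi$. Differentiate this expression, and take as the $a_i$ all the graphs and all the centres $a$, extended by zero.
\end{proof}

\begin{lema}\label{variation}
If $w(s,\Delta)$ is bounded and subanalytic on $(0,1)^2$, then there is $\theta>0$ such that $|\partial_\Delta w|\leq\Delta^{\theta-1}$ whenever $s^\theta\leq\Delta\leq\theta$ and the derivative exists.
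\end{lema}
\begin{proof}
Set the derivative equal to zero where it does not exist. By o-minimality, the total variation of $w(s,\cdot)$ is bounded independently of $s$. By Fatou's lemma, $\lim_{s\to0}|\partial_\Delta w|$ is integrable in $\Delta$. By \eqref{puiseux}, this limit is therefore less than $\Delta^{\theta-1}$ for some $\theta>0$ and all small $\Delta$. So the required inequality holds for $s<s(\Delta)$, where $s(\Delta)$ is a positive subanalytic function. This function exceeds a power of $\Delta$, and it suffices to decrease $\theta$.
\end{proof}

A \emph{selection} of a set-valued map $\Gamma$ is a map $v$ with $v(z)\in\Gamma(z)$ for every $z$.

\begin{teo}[Finiteness principle, \cite{FS}]\label{finiteness}
For every $m$ there is $\gamma\geq1$ with the following property. Let $\Gamma$ assign a non-empty compact convex subset of $\R^m$ to each point of a metric space. If $\Gamma$ has a $\lambda$-Lipschitz selection on every subset with at most $2^m$ points, then it has a $\gamma\lambda$-Lipschitz selection on the whole space.
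\end{teo}

Finally, we need three facts on symmetric matrices \cite{Bhatia}. The square root is monotone on non-negative matrices. The absolute value is $1$-Lipschitz for the Hilbert--Schmidt norm. If $\psi$ is smooth, then $M\mapsto\psi(M)$ is $C^1$, and at a diagonal matrix with entries $d_j$ its derivative is given by the Daleckii--Krein formula
\begin{equation}\label{DK}
\big(d_M\psi\,(E)\big)_{jk}=\frac{\psi(d_j)-\psi(d_k)}{d_j-d_k}\,E_{jk},
\end{equation}
where the quotient means $\psi'(d_j)$ if $d_j=d_k$.

\section{Almost monotone selections}

Theorem \ref{finiteness} bounds the norm of the derivative of a selection, but the dynamics requires control of its sign. In this section we prove a finiteness principle which gives that control. All constants here depend only on $n$.

Let $\Pi:\R\times\R^n\to\R^n$ be the projection. Consider the following data:
\begin{itemize}
\item an open set $X\subset\R\times\R^n$ and numbers $A>0$, $0<\eps<1$, $0<\lambda_0\leq\rho$;
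\item a continuous function $e:[0,+\infty)\to[0,A]$ vanishing on $[1,+\infty)$;
\item for every $z\in X$, a non-empty compact convex set $\Gamma(z)\subset\eps\rho\,\B$.
\end{itemize}
Put $G(z)=e(|\Pi z|)\,\Pi z$, and give $X$ the metric $\mathsf d(z,z')=|z-z'|+\lambda_0$ for $z\neq z'$. A selection $v$ of $\Gamma$ on a subset is \emph{admissible} if, on that subset,
$$|v(z)-v(z')-G(z-z')|\,\leq\,\eps\,\mathsf d(z,z').$$

\begin{prop}\label{selection}
There are $N$ and $C_0$, depending only on $n$, with the following property. Suppose that every subset of $X$ with at most $N$ points has an admissible selection. Then, on the set of points at Euclidean distance greater than $C_0\rho$ from the complement of $X$, there is a $C^1$ map $W$ such that
$$W(z)\in\Gamma(z)+C_0\big(\Gamma(z)-\Gamma(z)\big)+C_0\lambda_0\B,\qquad \Vert DW(z)-\Sigma(z)\,\Pi\Vert\leq C_0\,\eps,$$
where $\Sigma(z)$ is a symmetric matrix with eigenvalues in $[0,A]$.
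\end{prop}

For the proof, we measure the freedom that a selection has in each direction, and smooth each component at the corresponding scale. With the constant $\gamma$ of Theorem \ref{finiteness} for $m=n$, let $\mathcal U$ be the set of $1$-Lipschitz maps $u:(X,\mathsf d)\to\R^n$ such that $2\gamma\eps u$ is a selection of $\Gamma-\Gamma$. Define
$$\sigma(z)=\{u(z)\ :\ u\in\mathcal U\}+\lambda_0\B.$$
This set is convex and symmetric, it is compact by Tychonoff's theorem, and $\lambda_0\B\subset\sigma(z)\subset2\rho\B$. Each of its elements is the value at $z$ of a $1$-Lipschitz selection of $\sigma$.

\begin{lema}\label{centres}
If $N$ is large enough, then $\Gamma$ has a selection $c$ such that
\begin{equation}\label{centres_eq}
c(z')-c(z)-G(z'-z)\,\in\,C\eps\,\big(\sigma(z)+|z'-z|\,\B\big),\qquad z,z'\in X.
\end{equation}
\end{lema}
\begin{proof}
Put $k=2^n$, $k'=(n+1)k+1$ and $N=(n+1)k'+1$. For a finite set $Z$, let $\Gamma(z,Z)$ be the compact convex set of values at $z$ of admissible selections on $Z\cup\{z\}$. Let $\Gamma_j(z)$ be the intersection of these sets over all $Z$ with at most $j$ points. By Helly's theorem $\Gamma_{k'}(z)$ is non-empty. Choose $c(z)\in\Gamma_{k'}(z)\subset\Gamma_k(z)$.

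Fix $z\neq z'$, and let $D$ be the closed ball with centre $c(z')-G(z'-z)$ and radius $\eps\,\mathsf d(z,z')$. If each of $Z_0,\ldots,Z_n$ has at most $k$ points, then there is an admissible selection on $Z_0\cup\ldots\cup Z_n\cup\{z,z'\}$ with value $c(z')$ at $z'$. Its value at $z$ lies in every $D\cap\Gamma(z,Z_i)$. By Helly's theorem again, there is $v\in D\cap\Gamma_k(z)$.

The difference of two admissible selections is a $2\eps$-Lipschitz selection of $\Gamma-\Gamma$. Since $v$ and $c(z)$ lie in $\Gamma_k(z)$, Theorem \ref{finiteness} applies to the map $\Gamma-\Gamma$ with its value at $z$ replaced by $\{v-c(z)\}$. It gives $v-c(z)\in2\gamma\eps\,\sigma(z)$. Together with $v\in D$, this proves \eqref{centres_eq}.
\end{proof}

\begin{lema}\label{ellipsoids}
There is a smooth field $M$ of positive definite symmetric matrices on $X$ such that $\Vert DM\Vert\leq C$ and $C^{-1}M(z)\B\subset\sigma(z)\subset C\,M(z)\B$.
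\end{lema}
\begin{proof}
By John's theorem there is a positive definite $J(z)$ with $J\B\subset\sigma\subset\sqrt n\,J\B$. In particular $J\geq\lambda_0/\sqrt n$. Put $k=2^{n(n+1)/2}$ and $C_1=n^{3/2}k$, and consider the compact convex set
$$\mathcal K(z)=\{M\text{ symmetric}\ :\ M\geq J(z),\ \ M\B\subset C_1J(z)\B\}.$$

Given $z_1,\ldots,z_k$, choose $n\times n$ matrix fields $T_i$ whose columns are $1$-Lipschitz selections of $\sigma$, with $T_i(z_i)=J(z_i)$. Let $T$ be the $n\times nk$ matrix $(T_1,\ldots,T_k)$. The field $(TT^t)^{1/2}$ is a block of the absolute value of $\left(\begin{smallmatrix}0&T\\T^t&0\end{smallmatrix}\right)$, so it is $C$-Lipschitz. It maps $\B$ onto the image of the unit ball under $T$, which lies in $nk\,\sigma$. At $z_i$ we have $TT^t\geq J^2$. Hence $(TT^t)^{1/2}$ is a selection of $\mathcal K$ on these $k$ points.

By Theorem \ref{finiteness}, $\mathcal K$ has a $C$-Lipschitz selection $M_0$ on $(X,\mathsf d)$. The matrix $J^{-1}M_0$ has norm at most $C_1$ and determinant at least one, so its inverse is bounded. Thus $M_0$ satisfies the required inclusions.

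Take a smooth partition of unity $(\xi_j)$ on $\R^{n+1}$ with bounded overlap, supports of diameter at most $\lambda_0$, and $|\nabla\xi_j|\leq C/\lambda_0$. Choose a point $z_j\in X$ in each support which meets $X$, and put $M=\sum\xi_j\,M_0(z_j)$. Then $\Vert DM\Vert\leq C$ and $\Vert M-M_0\Vert\leq C\lambda_0$. Since $M,M_0\geq\lambda_0/\sqrt n$, both $M^{-1}M_0$ and $M_0^{-1}M$ are bounded, and the inclusions pass to $M$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{selection}]
Cut $X$ by a fine grid, and let $\tilde c$ be constant on each piece, equal to the value of $c$ at one of its points. Since $G$ is uniformly continuous and $\lambda_0\B\subset\sigma$, for a fine enough grid \eqref{centres_eq} remains true with $c(z')$ replaced by $\tilde c(z')$.

Let $\chi\geq0$ be a smooth radially non-increasing function on $\R^{n+1}$, with integral one and support in the unit ball. Put $c_\lambda(z)=\int\chi(u)\,\tilde c(z+\lambda u)\,du$. The map $G$ is odd, and by symmetry
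$$-\lambda^{-1}\int G(\lambda u)\otimes\nabla\chi(u)\,du\,=\,e_\lambda\,\Pi,$$
where $e_\lambda\in[0,A]$ is an average of values of $e$. Therefore \eqref{centres_eq} gives, for every unit vector $\xi$,
\begin{equation}\label{mollified}
c_\lambda(z)-c(z)\in C\eps\,(\sigma(z)+\lambda\B),\qquad \lambda\,\big(Dc_\lambda(z)-e_\lambda\Pi\big)\xi\in C\eps\,(\sigma(z)+\lambda\B).
\end{equation}

Choose a smooth $\psi\geq0$ supported in $[1,2]$ with $\int\psi(u)\,du/u=1$, so that $\int\psi(M/\lambda)\,d\lambda/\lambda$ is the identity matrix. Define
$$W(z)=\int_0^{\infty}\psi\big(M(z)/\lambda\big)\,c_\lambda(z)\,\frac{d\lambda}{\lambda},\qquad \Sigma(z)=\int_0^{\infty}\psi\big(M(z)/\lambda\big)\,e_\lambda\,\frac{d\lambda}{\lambda}.$$
Only $\lambda\in[\lambda_0/C,\,C\rho]$ contributes, so $W$ is defined and $C^1$ on the stated set. The matrix $\Sigma$ is symmetric with eigenvalues in $[0,A]$.

Fix $z$, and use an orthonormal basis in which $M(z)$ is diagonal, with entries $d_k$. By Lemma \ref{ellipsoids}, the $k$-th component of each vector in \eqref{mollified} is $O(\eps(d_k+\lambda))$. Since $\psi(d_k/\lambda)\neq0$ forces $\lambda\asymp d_k$, the $k$-th component of $W(z)-c(z)$ is $O(\eps d_k)$. So $W(z)-c(z)\in C\eps\,\sigma(z)$, which gives the first assertion.

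For the second one, write
$$\partial_\xi W=\int\psi(M/\lambda)\,\partial_\xi c_\lambda\,\frac{d\lambda}{\lambda}+\int\partial_\xi\big[\psi(M/\lambda)\big]\,\big(c_\lambda(z)-c(z)\big)\,\frac{d\lambda}{\lambda}.$$
The first integral is $\Sigma\,\Pi\xi+O(\eps)$, by the same reasoning. By \eqref{DK}, the $(j,k)$ entry of $\partial_\xi[\psi(M/\lambda)]$ vanishes unless $\lambda\in[d_j/2,d_j]\cup[d_k/2,d_k]$, a set of measure at most $2\log2$ for $d\lambda/\lambda$. On this set the entry is $O(1/\max\{d_j,d_k\})$. To see this, use the boundedness of $\psi$ if one of $d_j,d_k$ is less than half the other, and the boundedness of $\psi'$ otherwise. The entry multiplies a component of size $O(\eps\max\{d_j,d_k\})$. Hence the second integral is $O(\eps)$.
\end{proof}

\section{Virial vector fields}

In this section we construct the vector fields which will be paired with the momentum. They depend on a small parameter $r$, and they make a given subanalytic function almost homogeneous in $r$.

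Let $b\geq1$ be an integer and $\Omega\subset(0,1)\times\B$ a subanalytic set. Let $\phi(r,q)$ be subanalytic and $C^1$ on an open set containing $\Omega$, with
$$r^b\leq\phi\leq1,\qquad|\nabla_q\phi|\leq r^{-b}\qquad\text{on }\Omega.$$
For $(r,q)\in\Omega$ and $v\in\R^n$, put $\Lambda(v)=\big(r\,\partial_r\phi+\langle v,\nabla_q\phi\rangle\big)/\phi$.

\begin{prop}[Virial field]\label{virial}
For every $\beta\in\R$ and $\eps>0$ there are $\delta,r_0>0$ and a $C^1$ map $W(r,q)\in\R^n$, defined for $0<r<r_0$ and $|q|<2$, such that:
\begin{enumerate}
\item $|W|+|r\,\partial_rW|\leq r^\delta$ and $|W(r,0)|\leq r^b$;
\item $\Vert D_qW\Vert\leq2b+4$ and $\langle D_qW\,v,v\rangle\geq-\eps|v|^2$ for every $v$;
\item $|\Lambda(W)-\log\phi/\log r|\leq\eps$ on $\Omega$;
\item $|\Lambda(W)-\beta|\leq r^\delta$ at the points of $\Omega$ where $r^\delta\leq\phi/r^\beta\leq r^{-\delta}$.
\end{enumerate}
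\end{prop}

Put $A=2b+3$ and fix a small rational $\eps_1>0$. For $0<s<1$ and $d\geq0$ define
$$e_s(d)=\min\big\{A,\ \max\{0,\ \log d/\log s\}\big\},\qquad e_s(0)=A.$$
This function of $(s,d)$ is not definable, but the step function $\bar e_s=\eps_1\lfloor e_s/\eps_1\rfloor$ is. For $r\in[s/4,4s]$, $|q|\leq3$ and $\omega\in(0,1)$, let $\Gamma_{s,\omega}(r,q)$ be the compact convex set of vectors $v$ such that:
\begin{itemize}
\item $|v|\leq\omega$, and $v=0$ if $q=0$;
\item $|\Lambda(v)-\bar e_s(\phi)|\leq2\eps_1$ if $(r,q)\in\Omega$;
\item $|\Lambda(v)-\beta|\leq\omega$ if $(r,q)\in\Omega$ and $\omega\leq\phi/r^\beta\leq1/\omega$.
\end{itemize}

\begin{lema}\label{finite_points}
For every $N$ there is $\delta\in(0,1)$ with the following property. If $s$ is small and $\omega=s^\delta$, then for any $N$ points $(r_i,q_i)$ as above there are $v_i\in\Gamma_{s,\omega}(r_i,q_i)$ with
\begin{equation}\label{pairs}
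\big|v_i-v_j-\bar e_s(|q_i-q_j|)\,(q_i-q_j)\big|\leq2\eps_1|q_i-q_j|+\omega\,\frac{|r_i-r_j|}{s}+s^{A-1}.
\end{equation}
\end{lema}
\begin{proof}
Call $(s,\omega)$ good if such vectors exist for all $N$-tuples. This is a definable condition, and it is preserved when $\omega$ increases. It suffices to show that, for each fixed $\omega$, the pair is good for all small $s$. Indeed, the infimum of the good $\omega$ is then a definable function of $s$ tending to zero, so it is smaller than a positive power of $s$.

Suppose that this fails for some $\omega$. By definable choice there are definable arcs $(r_i(s),q_i(s))$ such that, for every small $s$, the vectors do not exist. Put
$$D=s\,\frac{d}{ds},\qquad b_i=\frac{Dr_i}{r_i},\qquad v_i=\frac{Dq_i}{b_i}.$$
We show that these vectors satisfy all the conditions for small $s$, which is a contradiction.

By \eqref{puiseux}, $b_i\to1$ and $v_i\to0$, and $v_i=0$ if $q_i$ vanishes identically. If the $i$-th arc lies in $\Omega$, then $\phi$ has an exponent $\beta_i\in[0,b]$ along it, and
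$$\Lambda(v_i)=\frac{D\phi}{b_i\,\phi}\to\beta_i,\qquad e_s(\phi)\to\beta_i.$$
Moreover $\beta_i=\beta$ if $\omega\leq\phi/r^\beta\leq1/\omega$ along the arc. So $v_i\in\Gamma_{s,\omega}(r_i,q_i)$ for small $s$.

Next,
$$v_i-v_j=\frac{D(q_i-q_j)}{b_i}+\frac{b_j-b_i}{b_ib_j}\,Dq_j.$$
With $w=r_i/r_j-1$ we have $b_i-b_j=Dw/(1+w)=O(|w|)$. Since $Dq_j\to0$, the last term is $o(|r_i-r_j|/s)$. If $q_i-q_j$ has exponent $\beta_{ij}\leq A$, then the first term is $\beta_{ij}(q_i-q_j)+o(|q_i-q_j|)$, while $e_s(|q_i-q_j|)\to\beta_{ij}$. Otherwise both the first term and $q_i-q_j$ are $o(s^A)$. In either case \eqref{pairs} holds for small $s$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{virial}]
Take $N$ from Proposition \ref{selection} and $\delta$ from Lemma \ref{finite_points}. For small $s$, use the coordinates $z=(\vartheta,q)$ with $\vartheta=s^{\delta/2}\,r/s$, and let $X$ be the set where $s/4<r<4s$ and $|q|<3$. Take
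$$\Gamma=\Gamma_{s,s^\delta},\qquad e=e_s,\qquad\lambda_0=s^{2b+1},\qquad\rho=s^\delta/(4\eps_1).$$
The last two terms in \eqref{pairs} equal $s^{\delta/2}|\vartheta_i-\vartheta_j|+s\lambda_0$. So the selections of the lemma are admissible, with $4\eps_1$ in the role of $\eps$. Since $\rho=o(s^{\delta/2})$, Proposition \ref{selection} gives a map $W_s$ defined for $s/2<r<2s$ and $|q|<2$.

The bound on $DW_s$ gives the second item if $\eps_1$ is small. It also gives $|r\,\partial_rW_s|=|\vartheta\,\partial_\vartheta W_s|\lesssim s^{\delta/2}$. The inclusion for $W_s$ gives $|W_s|\lesssim s^\delta$ and $|W_s(r,0)|\lesssim\lambda_0$. The function $\Lambda$ is affine in $v$, and its gradient has norm at most $r^{-2b}$. Hence the same inclusion gives
$$|\Lambda(W_s)-\bar e_s(\phi)|\leq2(1+2C_0)\,\eps_1+O(s)\qquad\text{on }\Omega,$$
and $|\Lambda(W_s)-\beta|\lesssim s^\delta$ where in addition $s^\delta\leq\phi/r^\beta\leq s^{-\delta}$. On $\Omega$ we also have $|\bar e_s(\phi)-\log\phi/\log r|\leq\eps_1+o(1)$.

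Finally, glue the maps $W_{2^{-k}}$ with a partition of unity $\xi_k(r)$ such that $|r\,\xi_k'|\leq C$. The bounds above survive convex combinations, and the only new term in the derivatives is $\sum r\,\xi_k'\,W_{2^{-k}}=O(r^\delta)$. The result follows with $\delta/3$ in place of $\delta$, if $\eps_1$ and $r_0$ are small enough.
\end{proof}

\section{Length of critical orbits}

In this section we prove the length estimate of Proposition \ref{confined}. Its role later is to prevent an orbit from being flatly tangent to the zero set of the potential.

From now on $F=-U$ and $r=|x|$. The momentum $y=g(x)\dot x$ satisfies $\dot y=\nabla F+O(|\dot x|^2+|d\mu|\,|\dot x|)$. A non-constant zero energy orbit never meets the origin. If the magnetic field is negligible along it, then for some $\eta\in(0,1]$,
\begin{equation}\label{motion}
\dot x=y+O(r^\eta|y|),\qquad\dot y=\nabla F(x)+O(r^{\eta-1}F),\qquad|y|^2=2F\,\big(1+O(r^\eta)\big).
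\end{equation}
These relations are all that the estimates below require.

\begin{prop}\label{length}
Let $F$ be real analytic, with $F(0)=0$ and $\nabla F(0)=0$. There are $\theta>0$, depending only on $F$, and a ball $B$ about the origin, depending also on $\eta$ and on the constants in \eqref{motion}, such that every solution of \eqref{motion} contained in $B-\{0\}$ for $t\geq t_0$ satisfies
$$F(x(t))\to0,\qquad\int_t^{+\infty}|\dot x|\,\leq\,F(x(t))^\theta.$$
\end{prop}
\begin{proof}
Choose $r_1<1$ such that $|\nabla F|\leq1$ for $|x|\leq r_1$. Apply Proposition \ref{virial}, calling its variables $(s,x)$, with
$$\phi(s,x)=F(x),\qquad\Omega=\{|x|\leq r_1,\ F(x)\geq s^4\},\qquad b=4,\qquad\eps=1/8.$$
Put $P_s=\langle W(s,x),y\rangle$. In the region $s^4\leq F\leq s$ we have $\langle W,\nabla F\rangle\geq7F/8$. There we also have $|W|\leq s^4+12r\leq13r$, because $F\leq r$. By \eqref{motion},
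$$\dot P_s\,\geq\,-|y|^2/8+7F/8-O(r^\eta)F.$$
Let $\ell$ denote arc length. If $B$ is small, then $|\dot x|,|y|\leq2\sqrt F$, and in this region
\begin{equation}\label{Ps}
\dot P_s\geq F/2,\qquad dP_s\geq\tfrac14\sqrt F\,d\ell,\qquad|P_s|\leq2s^\delta\sqrt F.
\end{equation}
In particular, the orbit cannot stay in the region forever. Put $m(t)=\sup_{t'\geq t}F(x(t'))$. This function is continuous and non-increasing, and shrinking $B$ makes it as small as we wish.

\smallskip
\noindent\emph{Claim:} $F(x(t))\geq m(t)^3$.
\smallskip

Suppose not, and put $s=m(t)$. After time $t$ the orbit starts an excursion into $\{F>s^3\}$ during which it reaches the level $s/2$. The excursion lies in the region above, so it ends. At both of its ends $|P_s|\leq2s^{\delta+3/2}$. On the other hand, it contains an arc of length at least $s/4$ on which $F\geq s/4$. By \eqref{Ps}, $P_s$ increases by at least $s^{3/2}/32$ during the excursion. This is impossible for small $s$, and the claim follows.

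Now let $s=m(t)>0$. By the claim, as long as $m\geq s/2$ we have $s^4\leq s^3/8\leq F\leq s$. So $m$ reaches $s/2$ in finite time. Until then $\sqrt F\geq s^2$, and \eqref{Ps} gives
$$d\ell\,\leq\,\frac{16\,s^\delta\,dP_s}{|P_s|+2s^{\delta+2}},\qquad|P_s|\leq2s^\delta.$$
The length covered in that time is at most $32\,s^\delta\log(1+s^{-2})$. Repeating this with $s/2,s/4,\ldots$, we find that $m\to0$ and that the length after time $t$ is at most $m(t)^{\delta/2}\leq F(x(t))^{\delta/6}$. If $m(t)=0$, then $x$ is constant after time $t$.
\end{proof}

\begin{rmrk}
Of the last relation in \eqref{motion}, only the upper bound was used. So the argument also excludes confined orbits of negative energy, which is the total instability asserted in \cite{Pal95}. That question is not our subject, and we make no use of this.
\end{rmrk}

\section{Asymptotic orbits I: monotonicity formula}\label{monotonicity_section}

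In this section we attach an exponent to an orbit and find an almost monotone function at the corresponding scale. The following definition lets us treat equilibria and singularities together.

\begin{defi}
Let $F$ be a $C^1$ subanalytic function on an open set $O\subset\R^n-\{0\}$, and let $b\geq1$ be an integer. A $C^1$ curve $(x,y):[t_0,T)\to O\times\R^n$, with $T\leq+\infty$, is \emph{$b$-tempered} if $x\to0$ and, for some $\eta\in(0,1]$, the curve satisfies \eqref{motion} and
\begin{equation}\label{tempered}
r^b\leq F\leq r^{\eta-2},\qquad|\nabla F|\leq r^{-b}.
\end{equation}
\end{defi}

Fix such a curve. Constants may depend on it, and all estimates are meant for $t$ close to $T$. Write
$$x=r\,q,\qquad y=\nu\,q+y_\tg,\qquad\nabla F=(\partial_rF)\,q+\nabla_\tg F,$$
with $y_\tg$ and $\nabla_\tg F$ orthogonal to $q$. Let $\alpha$ be the angle between $y$ and $-q$. In these variables \eqref{motion} gives
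\begin{equation}\label{polar}
\begin{aligned}
\dot r&=\nu+O(r^\eta|y|),&\quad r\,\dot\nu&=r\,\partial_rF+|y_\tg|^2+O(r^\eta F),\\
r\,\dot q&=y_\tg+O(r^\eta|y|),&\quad r\,\dot y_\tg&=r\,\nabla_\tg F-\nu\,y_\tg-|y_\tg|^2q+O(r^\eta F).
\end{aligned}
\end{equation}

Apply Proposition \ref{virial} to $\phi(r,q)=r^2F(rq/|q|)$, with $b+2$ in place of $b$ and $\eps=\eta/8$. The set $\Omega$ consists of the pairs with $r<1$ and $|q|=1$ such that $rq\in O$ satisfies \eqref{tempered}. The number $\beta$ is arbitrary for the moment, and we may suppose that $\delta\leq\eta$. Write $\Lambda=\Lambda(W)$ and define
$$P=-r\,\big(\nu+\langle W(r,q),y_\tg\rangle\big)=r\sqrt{2F}\,\big(\cos\alpha+O(r^\delta)\big).$$

\begin{lema}\label{action}
The action $S(t)=\int_t^TF\,dt$ is finite, $P\asymp S$, and
$$r^{1+b/2}\,\lesssim\,S\,\lesssim\,r\sqrt F\,\leq\,r^{\eta/2}.$$
\end{lema}
\begin{proof}
We have $\Lambda F=2F+r\,\partial_rF+r\langle W,\nabla_\tg F\rangle$. By \eqref{polar} and the first two items of Proposition \ref{virial},
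\begin{equation}\label{Pdot}
\begin{aligned}
-\dot P&=\Lambda F+\langle D_qW\,y_\tg,y_\tg\rangle+O(r^\delta F)\\
&=F\,\big(\Lambda+2\lambda\sin^2\alpha+O(r^\delta)\big),\qquad-\eta/8\leq\lambda(t)\leq C.
\end{aligned}
\end{equation}
The third item gives $7\eta/8\leq\Lambda\leq b+3$, so $-\dot P\asymp F$. Since $|P|\lesssim r\sqrt F\leq r^{\eta/2}\to0$, integration gives $P\asymp S$ and the upper bound. For the lower bound, use $F\,dt\gtrsim\sqrt F\,d\ell$ until the radius first drops to half of its present value.
\end{proof}

We use $\tau=-\log S$ as a new time. By the lemma, $\tau\asymp|\log r|$ and
\begin{equation}\label{times}
d\tau=\frac{F}{S}\,dt\,\gtrsim\,\frac{\sqrt F}{r}\,dt.
\end{equation}
Define the \emph{exponent} $l$ of the curve by
$$\kappa=1+\frac l2=\limsup_{t\to T}\,\frac{\log S}{\log r}\ \in\ [\eta/2,\,1+b/2].$$
It does not depend on $W$. From now on we take $\beta=2\kappa$, and we put
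$$\Phi=P/r^\kappa.$$
When $W=0$ and $l$ is the degree of the first non-zero jet, $-\Phi$ corresponds to the Lyapunov function of \cite{Burgos}.

\begin{prop}[Monotonicity formula]\label{monotonicity}
There are $C,\delta_1>0$ such that, for large $\tau$, we have $r^\delta\leq e^{-\delta_1\tau}$ and
\begin{equation}\label{mono}
C^{-1}\sin^2\alpha-Ce^{-\delta_1\tau}\,\leq\,-\frac{d\log\Phi}{d\tau}\,\leq\,C\sin^2\alpha+Ce^{-\delta_1\tau}.
\end{equation}
Moreover, $\Phi$ has a finite limit and $\log\Phi=o(\tau)$.
\end{prop}
\begin{proof}
We have $-P\dot r/r=2F\,(\cos^2\alpha+O(r^\delta))$. Together with \eqref{Pdot}, this gives
$$-\frac{d\log\Phi}{d\tau}=\frac SP\;\Xi,\qquad\Xi=\Lambda-2\kappa+2(\kappa+\lambda)\sin^2\alpha+O(r^\delta).$$
Choose $\delta_1$ so that $r^{\delta/4}\leq e^{-\delta_1\tau}$. We first prove \eqref{mono} at those large times when $|\log\Phi|\leq\delta_1\tau$. At such a time
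$$r^{\delta/4}\,\leq\,\Phi=\sqrt{2F/r^l}\,\big(\cos\alpha+O(r^\delta)\big)\,\leq\,r^{-\delta/4},$$
and in particular $\phi/r^\beta=F/r^l\geq r^\delta$. There are two cases.

If $F/r^l\leq r^{-\delta}$, then $\Lambda=2\kappa+O(r^\delta)$ by the fourth item of Proposition \ref{virial}. Since $\kappa+\lambda\geq3\eta/8$, we get \eqref{mono}.

If $F/r^l>r^{-\delta}$, then $|\cos\alpha|\lesssim r^{\delta/4}$. So $\sin^2\alpha\geq1/2$ and $\Xi=\Lambda+2\lambda+o(1)\in[\eta/2,C]$, and again we get \eqref{mono}.

By the choice of $\kappa$, $\liminf\tau^{-1}\log\Phi=0$. Hence $\log\Phi>-\delta_1\tau$ for all large $\tau$, and there are arbitrarily large $\tau_1$ with $\log\Phi(\tau_1)\leq\delta_1\tau_1/2$. After such a time, and as long as $\log\Phi\leq\delta_1\tau$, inequality \eqref{mono} gives $\log\Phi\leq\delta_1\tau_1/2+1<\delta_1\tau$. By continuity this persists forever. So \eqref{mono} holds for all large $\tau$, and $\log\Phi+C\delta_1^{-1}e^{-\delta_1\tau}$ is non-increasing. The last two assertions follow.
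\end{proof}

At this point $l$ could be irrational, and the limit of $\Phi$ could be zero. Even a positive limit gives only the integrability of $\sin^2\alpha$, whereas we need that of $\sin\alpha$. The next section provides the tool for all three problems.

\section{Asymptotic orbits II: \L ojasiewicz inequality}

In this section we show that an orbit can be almost radial only near finitely many values of $F/r^l$. We have no bound on the second derivatives of this function, so we use critical tuples of points in place of critical points.

For parameters $s\in(0,1)$, $l\in[-2,b]$ and $c>0$, consider
$$h(u,q)=\frac{F(s\,u\,q/|q|)}{c\,u^l},\qquad X_s=\{(u,q)\in[1/2,2]\times S^{n-1}\ :\ s\,u\,q\in O\}.$$
As $u$ and $l$ range over compact intervals, $h$ is subanalytic in all its variables and parameters.

\begin{defi}
Let $k>0$. A tuple of $2^{n+1}$ points $(u_i,q_i)$ in $X_s$ is \emph{$k$-regular} if there are $(w_i,W_i)\in\R\times\R^n$ such that, for all $i,j$,
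\begin{gather}
|w_i|+|W_i|\leq k^{-1/2},\label{reg1}\\
\big|w_i\,\partial_uh+\langle W_i,\nabla_qh\rangle-1\big|\leq|h-1|/k\qquad\text{at }(u_i,q_i),\label{reg2}\\
|w_i-w_j|\leq|u_i-u_j|/k,\qquad|W_i-W_j|\leq|q_i-q_j|/k.\label{reg3}
\end{gather}
Otherwise the tuple is \emph{$k$-critical}. The triple $(s,l,c)$ is $k$-critical if it has a $k$-critical tuple.
\end{defi}

A $k$-critical tuple remains critical when $k$ increases. The first of the two results of this section does not involve any dynamics.

\begin{prop}\label{critical_values}
There is a finite set $\mathcal C\subset\Q\times(0,+\infty)$, depending only on $F$ and $b$, with the following properties.
\begin{enumerate}
\item Suppose that $(s_j,l,c_j)$ is $k_j$-critical, with $s_j\to0$, $k_j\to0$ and $\log c_j/\log s_j\to l$. Then a subsequence of $c_j/s_j^l$ converges to some $a$ with $(l,a)\in\mathcal C$.
\item For $(l,a)\in\mathcal C$ there are $C>0$ and $\theta\in(0,1/2)$ such that, if $(s,l,c)$ is $k$-critical with $k\geq s$ and $\Delta=|c/s^l-a|\leq\theta$, then
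$$\Delta\,\leq\,s^\theta+C\,k^{1/(2-2\theta)}.$$
\end{enumerate}
\end{prop}
\begin{proof}
Let $\mathcal D$ be the subanalytic set of triples which are $k$-critical for some $k$. On $\mathcal D$, let $k_*$ be $s$ plus the infimum of these $k$. By definable choice, there is a $k_*$-critical tuple $\zeta=((u_i,q_i))_i$ depending subanalytically on $(s,l,c)\in\mathcal D$.

Apply Lemma \ref{preparation}, with $\pi=(s,l)$, to the indicator function of $\mathcal D$ and to the coordinates of
$$u_i,\qquad q_i,\qquad u_i-u_j,\qquad q_i-q_j,\qquad F(s\,u_iq_i)/u_i^l-c,$$
all extended by zero outside $\mathcal D$. Add the zero function to the resulting list of functions $a_m(s,l)$, and put
$$\Delta_*=\min_m|c-a_m(s,l)|/c\,\leq\,1.$$

At a point of $\mathcal D$ with $\Delta_*>0$, take $(w_i,W_i)=c\,\partial_c(u_i,q_i)$. By the chain rule,
$$w_i\,\partial_uh+\langle W_i,\nabla_qh\rangle-1=\partial_c\big[F(s\,u_iq_i)/u_i^l-c\big],$$
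and the bracket equals $c\,(h-1)$. By Lemma \ref{preparation}, these vectors satisfy \eqref{reg2} and \eqref{reg3} for every $k\leq\Delta_*/C$. Since $\zeta$ is $k_*$-critical, we conclude that
\begin{equation}\label{kstar}
k_*\,\gtrsim\,\min\big\{\Delta_*,\ |c\,\partial_c\zeta|^{-2}\big\}\,\gtrsim\,\Delta_*^2.
\end{equation}
The second inequality uses Lemma \ref{preparation} and the boundedness of $\zeta$.

Let $\mathcal C$ be the set of pairs $(l,a)$ with $a>0$ such that $a_m(s,l)/s^l\to a$ as $s\to0$, for some $m$. For each $m$, the set of those $l$ for which the germ $a_m(\cdot,l)$ is non-zero with exponent $l$ is subanalytic, because the exponent is the limit of $s\,\partial_sa_m/a_m$. This set is contained in $\Q$, so it is finite. Hence $\mathcal C$ is finite.

In the first item $k_*\leq k_j+s_j\to0$, so $\Delta_*\to0$. Along a subsequence, $a_m(s_j,l)/c_j\to1$ for a fixed $m$. Then $a_m(\cdot,l)$ is positive with exponent $l$, and the item follows.

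In the second item we may suppose that $s^\theta\leq\Delta\leq\theta$, which makes $s$ small when $\theta$ is small. As $s\to0$, each $a_m(s,l)/s^l$ either stays away from $a$ or differs from it by at most a positive power of $s$. So $\Delta_*\gtrsim\Delta$ if $\theta$ is small. Lemma \ref{variation}, applied to $\zeta(s,l,s^l(a\pm\Delta))$, gives $|c\,\partial_c\zeta|\lesssim\Delta^{\theta-1}$. By \eqref{kstar}, $2k\geq k_*\gtrsim\Delta^{2-2\theta}$.
\end{proof}

Return to the curve of section \ref{monotonicity_section} and its exponent $l$. For a large integer $j$, let $s_j$ and $\Phi_j$ be the values of $r$ and $\Phi$ at $\tau=j$, and put
$$c_j=\tfrac12\,\Phi_j^2\,s_j^l,\qquad K_j=\int_j^{j+1}\sin^2\alpha\;d\tau+e^{-\delta_1j}.$$
Note that $K_j\geq s_j$.

\begin{prop}\label{almost_radial}
There is $R\geq1$ such that $(s_j,l,c_j)$ is $RK_j$-critical whenever $K_j$ is small enough.
\end{prop}
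\begin{proof}
Write $s,c,K$ for $s_j,c_j,K_j$. The constants below are independent of $j$ and $R$. On the interval $j\leq\tau\leq j+1$, use the McGehee variables of exponent $l$,
$$u=\frac rs,\qquad\frac{y}{\Phi_j\,r^{l/2}}=\hat\nu\,q+Y,\quad Y\perp q,\qquad d\hat t=\Phi_j\,r^{l/2-1}\,dt,$$
and denote $d/d\hat t$ by a prime. Along the curve $h=2F/(\Phi_j^2r^l)$, and $r^\eta\leq r^\delta\leq K$. So $\hat\nu^2+|Y|^2=h\,(1+O(K))$. By \eqref{mono}, $\Phi/\Phi_j=1+O(K)$, while the definition of $P$ gives $\Phi/\Phi_j=-\hat\nu+O(K|Y|)$. Therefore
\begin{equation}\label{near_one}
|\hat\nu+1|\lesssim K(1+|Y|),\qquad|h-1|\lesssim K+|Y|^2.
\end{equation}
Equations \eqref{polar} become
\begin{equation}\label{mcgehee}
\begin{aligned}
u'/u&=\hat\nu+O(K\sqrt h),&\quad\hat\nu'&=\tfrac12\,u\,\partial_uh+\kappa|Y|^2+O(Kh),\\
q'&=Y+O(K\sqrt h),&\quad Y'&=\tfrac12\,\nabla_qh-\kappa\,\hat\nu\,Y-|Y|^2q+O(Kh).
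\end{aligned}
\end{equation}

Since $S\asymp\Phi_jr^\kappa$, we have $d\tau\asymp h\,d\hat t$. Over the interval this gives
\begin{equation}\label{integrals}
\int h\,d\hat t\asymp1,\qquad\int|Y|^2\,d\hat t\lesssim K.
\end{equation}
By \eqref{near_one}, for small $K$ the $\hat t$-length of the interval is at least some constant $t_*\in(0,1/4]$. Let $I$ be its initial part of length $t_*$. By the equation for $u$, the point $(u,q)$ stays in $X_s$ on $I$.

Put $k=RK$, with $K$ so small that $k<1$, and suppose that every tuple is $k$-regular. Conditions \eqref{reg1} and \eqref{reg2} define a compact convex set at each point of $X_s$. In the coordinates $(\sqrt k\,u,\,q)$ for points and $(\sqrt k\,w,\,W)$ for values, \eqref{reg3} implies that the selections on tuples are $k^{-1}$-Lipschitz. Theorem \ref{finiteness} gives a field $(w,W)$ on all of $X_s$ which satisfies \eqref{reg1} and \eqref{reg2} and is $\gamma k^{-1}$-Lipschitz in these coordinates. Along the curve, almost everywhere on $I$,
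$$\sqrt k\,|w'|+|W'|\,\lesssim\,\big(\sqrt k\,|u'|+|q'|\big)/k\,\lesssim\,\big(\sqrt k+|Y|\big)/k.$$

Consider the functions
$$Q=\frac wu\,(\hat\nu+1)+\langle W,Y\rangle,\qquad E=\frac Kk+\frac{|Y|}{\sqrt k}+\frac{|Y|^2}{k}.$$
By \eqref{near_one} and $K\leq k<1$, the terms of $Q'$ in which the field is differentiated satisfy
$$|(w/u)'(\hat\nu+1)|\lesssim\frac Kk\Big(1+\frac{|Y|}{\sqrt k}\Big)^2\lesssim E,\qquad|\langle W',Y\rangle|\lesssim E.$$
By \eqref{mcgehee} and \eqref{reg1}, and then by \eqref{reg2} and \eqref{near_one}, the remaining terms are
$$\frac wu\,\hat\nu'+\langle W,Y'\rangle=\tfrac12\big(w\,\partial_uh+\langle W,\nabla_qh\rangle\big)+O(E)=\tfrac12+O(E).$$
So $Q'=1/2+O(E)$, and $\int_IE\,d\hat t\lesssim R^{-1/2}$ by \eqref{integrals}. The first and the last third of $I$ each contain a time at which $|Y|^2\lesssim K$, and hence $|Q|\lesssim R^{-1/2}$. Integrating between these two times gives $t_*/6\lesssim R^{-1/2}$. This is false for large $R$.
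\end{proof}

\section{Existence of the asymptote}

In this section we combine the last three propositions. The statements of the introduction follow from the next theorem.

\begin{teo}\label{general}
Let $\mathcal C$ be the finite set of Proposition \ref{critical_values}. For every $b$-tempered curve, $x/|x|$ has finite length, and there is $a$ such that $(l,a)\in\mathcal C$, where $l$ is the exponent of the curve. The time $T$ is finite exactly when $l<2$, and
$$
\begin{cases}
r^{1-l/2}\sim(l/2-1)\sqrt{2a}\;t&\text{if }l>2,\\
\log r\sim-\sqrt{2a}\;t&\text{if }l=2,\\
r^{1-l/2}\sim(1-l/2)\sqrt{2a}\,(T-t)&\text{if }l<2.
\end{cases}
$$
\end{teo}
\begin{proof}
\emph{The limit of $\Phi$.} By Proposition \ref{monotonicity}, $\sum_{j\leq J}K_j=o(J)$, so $K_j\to0$ along a subsequence. Also $\log\Phi_j=o(|\log s_j|)$, so $\log c_j/\log s_j\to l$. By Proposition \ref{almost_radial} and the first item of Proposition \ref{critical_values}, the limit $a$ of $\Phi^2/2$ satisfies $(l,a)\in\mathcal C$. In particular $a>0$.

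\smallskip
\emph{The length of $q$.} Since $a>0$, integrating \eqref{mono} gives
$$\sum_{i\geq j}K_i\,\lesssim\,|\Phi_j^2/2-a|+e^{-\delta_1j}.$$
So $K_j\to0$, and Proposition \ref{almost_radial} applies to every large $j$. By the second item of Proposition \ref{critical_values},
$$|\Phi_j^2/2-a|\,\lesssim\,s_j^\theta+K_j^{1/(2-2\theta)}.$$
Choose $\delta_2\in(0,\delta_1]$ with $s_j^\theta\leq e^{-\delta_2j}$, and put $\tilde K_j=K_j+e^{-\delta_2j}$ and $Z_j=\sum_{i\geq j}\tilde K_i$. As $1/(2-2\theta)<1$, the two inequalities give $Z_j^{1-\theta}\lesssim\tilde K_j^{1/2}$. By concavity,
$$Z_j^\theta-Z_{j+1}^\theta\,\geq\,\theta\,\tilde K_j\,Z_j^{\theta-1}\,\gtrsim\,\tilde K_j^{1/2}.$$
Hence $\sum K_j^{1/2}$ converges. By \eqref{polar}, \eqref{times} and the Cauchy--Schwarz inequality,
$$\int|\dot q|\,dt\,\lesssim\,\int(\sin\alpha+r^\eta)\,d\tau\,\lesssim\,\sum_jK_j^{1/2}\,<\,+\infty.$$

\smallskip
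\emph{The radius.} We now know that $S\asymp r^\kappa$, that is, $r\asymp e^{-\tau/\kappa}$. By the definition of $P$, $\dot r=-\Phi\,r^{l/2}+O(r^\delta\sqrt F)$. By \eqref{times},
$$r^{-l/2}\,dr=-\Phi\,dt+O\big(r^{1-l/2+\delta}\big)\,d\tau.$$
If $l\geq2$, integrate from a fixed time to $t$. The error is $o(r^{1-l/2})$ for $l>2$, and it is bounded for $l=2$. If $l<2$, integrate from $t$ to $T$, and the error is again $o(r^{1-l/2})$. Since $\Phi\to\sqrt{2a}$, the remaining assertions follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The orbit has zero energy and satisfies \eqref{motion}. By Proposition \ref{length} it has finite length, and $r\leq F^\theta$ for large $t$. So a tail of the orbit is $b$-tempered, with $b=\lceil1/\theta\rceil$ and $O$ a fixed punctured ball. Both depend only on the expression of $U$ in the normalized chart. Since $F\lesssim r^2$, Lemma \ref{action} gives $S\lesssim r^2$, so $l\geq2$. Now apply Theorem \ref{general}.
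\end{proof}

\begin{proof}[Proof of Proposition \ref{confined}]
The constants in \eqref{motion} are the same for all non-constant zero energy orbits, so Proposition \ref{length} gives the estimate. It also gives $\dot x\to0$. Thus the orbit converges in phase space, necessarily to a fixed point $(p',0)$ with $U(p')=0$. If $p'\neq p$, then \eqref{negligible} gives $|d\mu|\lesssim|U|^{1/2}$ along a tail of the orbit. So the magnetic field is negligible with respect to $p'$ as well, and Theorem \ref{main} applies at $p'$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{weak}]
By the result of \cite{Burgos} recalled in the introduction, $x/|x|$ accumulates only on critical points of $f$ where $f\leq0$. As zero is a regular value, $f<0$ on this compact set. So $|U|\gtrsim r^{l_0}$ along a tail of the orbit, and there $r\,|d\mu|\lesssim r^d\lesssim r\,|U|^{1/2}$. Theorem \ref{main} applies.
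\end{proof}

\begin{proof}[Proof of Proposition \ref{collision}]
Apply \eqref{puiseux} to the extreme values of $F$ and $|\nabla F|$ on the sphere of radius $r$. This gives $\eta\in(0,1]$ and $b$ such that $r^{-\eta}\leq F\leq r^{\eta-2}$ and $|\nabla F|\leq r^{-b}$ near the origin. The energy is $O(r^\eta F)$ and the magnetic force is $O(F)$, so \eqref{motion} holds and a tail of the orbit is $b$-tempered. As in Lemma \ref{action}, the lower bound on $F$ gives $S\gtrsim r^{1-\eta/2}$. Hence $-2<l<0$, and Theorem \ref{general} applies.
\end{proof}

\section{Sharpness of the hypotheses}\label{sharpness}

This section contains the two examples announced in the introduction. In both the metric is Euclidean.

\subsection{A magnetic spiral}
In cylindrical coordinates $(\varrho,\varphi,z)$ on $\R^3$, consider the polynomial system
$$U=z^2-\varrho^6,\qquad\mu=\varrho^4\,d\varphi=(x_1^2+x_2^2)(x_1\,dx_2-x_2\,dx_1).$$
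The plane $z=0$ is invariant. On it, the equations say that $\varrho^2\dot\varphi+\varrho^4$ is constant and that $\ddot\varrho=\varrho\,\dot\varphi^2+4\varrho^3\dot\varphi+6\varrho^5$. They are solved by
$$\dot\varrho=-\varrho^3,\qquad\varphi=\log\varrho.$$
This orbit converges to the equilibrium and turns infinitely many times. Along it $|x|\,|d\mu|=4\,|U|^{1/2}$, so Theorem \ref{main} fails if $\eta=0$ is allowed in \eqref{negligible}.

Here $l_0=2$ and $d=3$, so the weak magnetism hypothesis holds. The direction of the orbit accumulates on the whole equator, which is a component of the critical locus of $f=z^2$ with critical value zero. Thus Corollary \ref{weak} needs its regular value hypothesis. Under weak magnetism alone, the component in the result of \cite{Burgos} cannot be replaced by a point.

\subsection{The spiral of Cotes}
For $U=-r^{-2}$ in the plane, the equations $\dot r=-1/r$ and $\dot\varphi=1/r^2$ define a zero energy orbit, a classical logarithmic spiral. It reaches the origin in finite time with $\varphi=-\log r$. So Proposition \ref{collision} fails if $|x|^2\,U$ is only assumed to be bounded.

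\begin{thebibliography}{99}

\bibitem{Bhatia} R. Bhatia, \emph{Matrix Analysis}, Graduate Texts in Mathematics 169, Springer, 1997.

\bibitem{Burgos} J. M. Burgos, \emph{McGehee blowup for Lagrangian systems and instability of equilibria}, J. Differential Equations 454 (2026), 114005; arXiv:2506.19135.

\bibitem{CH} B. Choi and P.-K. Hung, \emph{Thom's gradient conjecture for nonlinear evolution equations}, arXiv:2405.17510.

\bibitem{Devaney} R. L. Devaney, \emph{Morse--Smale singularities in simple mechanical systems}, J. Differential Geom. 15 (1980), 285--305.

\bibitem{DJK} T. Do, A. Jentzen and B. Kuckuck, \emph{On the gradient conjecture at infinity: finite spherical length for gradient trajectories of definable potentials}, arXiv:2610.29211.

\bibitem{vdDM} L. van den Dries and C. Miller, \emph{Geometric categories and o-minimal structures}, Duke Math. J. 84 (1996), 497--540.

\bibitem{FS} C. Fefferman and P. Shvartsman, \emph{Sharp finiteness principles for Lipschitz selections}, Geom. Funct. Anal. 28 (2018), 1641--1705.

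\bibitem{Gruen} F. Gruen, \emph{Non-sufficiency of smoothness in the gradient conjecture}, arXiv:2408.10582.

\bibitem{KF} V. V. Kozlov and S. D. Furta, \emph{Asymptotic Solutions of Strongly Nonlinear Systems of Differential Equations}, Springer, 2013.

\bibitem{KP} V. V. Kozlov and V. P. Palamodov, \emph{On asymptotic solutions of the equations of classical mechanics}, Dokl. Akad. Nauk SSSR 263 (1982), 285--289.

\bibitem{KMP} K. Kurdyka, T. Mostowski and A. Parusi\'nski, \emph{Proof of the gradient conjecture of R. Thom}, Ann. of Math. 152 (2000), 763--792.

\bibitem{LR} J.-M. Lion and J.-P. Rolin, \emph{Th\'eor\`eme de pr\'eparation pour les fonctions logarithmico-exponentielles}, Ann. Inst. Fourier 47 (1997), 859--884.

\bibitem{Loj} S. \L ojasiewicz, \emph{Sur les trajectoires du gradient d'une fonction analytique}, Seminari di Geometria 1982--1983, Universit\`a di Bologna, 115--117.

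\bibitem{McGehee} R. McGehee, \emph{Triple collision in the collinear three-body problem}, Invent. Math. 27 (1974), 191--227.

\bibitem{Miller} C. Miller, \emph{Expansions of the real field with power functions}, Ann. Pure Appl. Logic 68 (1994), 79--94.

\bibitem{MM} R. Moeckel and R. Montgomery, \emph{No infinite spin for planar total collision}, J. Amer. Math. Soc. 38 (2025), 225--241.

\bibitem{Pal95} V. P. Palamodov, \emph{Stability of motion and algebraic geometry}, Amer. Math. Soc. Transl. Ser. 2, 168 (1995), 5--20.

\bibitem{Pal20} V. P. Palamodov, \emph{On inversion of the Lagrange--Dirichlet theorem and instability of conservative systems}, Russian Math. Surveys 75 (2020), 495--508.

\bibitem{Par} A. Parusi\'nski, \emph{Lipschitz stratification of subanalytic sets}, Ann. Sci. \'Ecole Norm. Sup. 27 (1994), 661--696.

\bibitem{Simon} L. Simon, \emph{Asymptotics for a class of non-linear evolution equations, with applications to geometric problems}, Ann. of Math. 118 (1983), 525--571.

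\bibitem{WY} Z. Wang and G. Yu, \emph{No infinite spin in the $n$-body problem in all dimensions}, arXiv:2609.33250.

\bibitem{Yuan} X. Yuan, \emph{Zero-energy asymptotic motions and Arnold's instability problem}, arXiv:2611.19880.

\end{thebibliography}

\end{document}
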